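\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\BB}{{\bf B}}
\newcommand{\CC}{{\bf C}}
\newcommand{\PP}{{\bf P}}
\newcommand{\Span}{\operatorname{span}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Classification and Degree Estimates for Proper Holomorphic Mappings from $\BB^n$ into $\BB^N$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $\BB^n$ be the unit ball of $\CC^n$, $n\ge2$, and let $Rat(\BB^n,\BB^N)$ be the set of rational proper holomorphic maps from $\BB^n$ into $\BB^N$. Two maps are called equivalent when they differ by automorphisms of the source and the target. We do not distinguish $F$ from $(F,0,\dots,0)$.

By the work of Webster [W79], Faran [Fa86] and Huang [Hu99], every such map is equivalent to the identity if $N\le 2n-2$. Huang--Ji [HJ01] and Hamada [Ha05] settled $N=2n-1$ and $N=2n$. Huang--Ji--Xu [HJX06] proved that for $n\ge4$ and $N\le 3n-4$ the only classes are those of the D'Angelo maps
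$$F_\theta(z',z_n)=(z',\ z_n\cos\theta,\ z_nz'\sin\theta,\ z_n^2\sin\theta),\qquad 0\le\theta\le\pi/2 .$$
Andrews--Huang--Ji--Yin [AHJY16] carried the classification to $N=3n-3$. For larger $N$, the main progress has concerned the possible target dimensions. Huang--Ji--Yin [HJY14] found a third gap and Gao--Ng [GN24] found further ones. Recently Wang--Yue--Zhou [WYZ26] proved Ebenfelt's sum of squares conjecture [Eb17], and with it the gap conjecture: if $k(k+1)/2<n$ and $kn<N<(k+1)n-k(k+1)/2$, then every map is equivalent to one into $\BB^{kn}$. That result, which reaches $N\approx\sqrt2\,n^{3/2}$, does not say what the maps are.

In this paper we find all the maps, in that whole range and on to $N\approx n^{5/3}/4$. Let $T$ be a $(k-1)\times nk$ matrix with operator norm $\|T\|\le1$. For $z\in\BB^n$ the linear equation $g=T\big(z\otimes(1,g)\big)$ has a unique solution $g=g_T(z)\in\CC^{k-1}$. Put
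\begin{equation}\label{FT}
F_T(z)=(I-T^*T)^{1/2}\big(z\otimes(1,g_T(z))\big)\in\CC^{kn}.
\end{equation}

\begin{theorem}\label{main}
Each $F_T$ belongs to $Rat(\BB^n,\BB^{kn})$ and has degree at most $k$. Conversely, let $k\ge1$ satisfy
$$k(k+1)/2<n\qquad\text{or}\qquad k\le n^{2/3}/4 .$$
If $N<(k+1)n-k(k+1)/2$, then every $F\in Rat(\BB^n,\BB^N)$ is equivalent to $F_T$ for some $(k-1)\times nk$ matrix $T$ with $\|T\|\le 1$.
\end{theorem}

The case $k=2$ is the theorem of [HJX06] (see Remark \ref{k2}). The case $k=3$ covers all $N\le4n-7$ for $n\ge7$. The gap conjecture follows at once, and our proof does not use [WYZ26]. Since $N<n(n+1)/2$ throughout, the rationality theorem of [HJX05] extends Theorem \ref{main} to proper holomorphic maps that are $C^3$ up to the boundary. The exponent $5/3$ is optimal:

\begin{theorem}\label{sharp}
For each $n\ge4$ there is a cubic polynomial map in $Rat(\BB^n,\BB^N)$, with $N\le(2+o(1))\,n^{5/3}$, that is not equivalent to $F_T$ for any $k$ and $T$.
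\end{theorem}

D'Angelo conjectured that $\deg F\le (N-1)/(n-1)$ for $n\ge3$. The iterated Whitney maps attain this bound. It is known for geometric rank one [HJX06], for $n\ge7$ and $N\le 4n-6$ [JY20], and for monomial maps [LP12]. See [HSY26] for the present state of the problem and for $n=2$.

\begin{theorem}\label{degree}
Let $F\in Rat(\BB^n,\BB^N)$ with $n\ge3$. Then $\deg F\le (N-1)/(n-1)$ in each of the following cases:

{\rm(a)} $F$ has geometric rank at most $n-2$, or $N<n(n+1)/2$;

{\rm(b)} $F$ is equivalent to some $F_T$;

{\rm(c)} $N<2^{\lfloor n/24\rfloor}$.
\end{theorem}

We do not settle the conjecture for maps of geometric rank $n-1$ outside these cases. For arbitrary maps we have the following estimate.

\begin{theorem}\label{general}
If $F\in Rat(\BB^n,\BB^N)$ and $N\le\binom{n+t-1}{t}$, then $\deg F\le\binom{n+t-1}{t-1}$. In particular $\deg F=O(N^{n/(n-1)})$ for fixed $n$.
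\end{theorem}

For $n=2$ this is Meylan's bound $N(N-1)/2$ [Me06]. For $n\ge3$ it lowers the order of the quadratic bound of D'Angelo--Lebl [DL09].

Formula (\ref{FT}) is a finite-dimensional case of the realization formula for contractive multipliers of the Drury--Arveson space [BTV01]. The substance of Theorem \ref{main} is that a small codimension forces $F$ to be such a multiplier. This is proved in \S3, after the preparations of \S2. Theorems \ref{main} and \ref{sharp} are proved in \S4, and the degree estimates in \S5.

\section{Notation and preliminaries}

On $\CC^{n+1}$, and likewise on $\CC^{N+1}$, write $\langle z,w\rangle=-z_0\bar w_0+\sum_{j\ge1}z_j\bar w_j$. The ball is the set of negative lines. ``Generic'' means outside a proper Zariski closed subset.

Let $F\in Rat(\BB^n,\BB^N)$ have degree $d$. Let $\Phi:\CC^{n+1}\to\CC^{N+1}$ be its lift by forms of degree $d$ without common factor. By Cima--Suffridge [CS90], $\Phi$ has no zero over the closed ball. Polarizing the boundary equation gives
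\begin{equation}\label{A}
\langle\Phi(z),\Phi(w)\rangle=\langle z,w\rangle\,A(z,\bar w),
\end{equation}
where $A$ is a Hermitian polynomial of bidegree $(d-1,d-1)$ and $A(z,\bar z)>0$ over the ball. An equivalence changes $A$ by a positive factor and a substitution from $U(n,1)$. Conversely $A$ determines $F$ up to an automorphism of the target, because the span of the values of $\Phi$ contains a negative vector and is therefore nondegenerate.

Let $K$ be the rank of the coefficient matrix of $A$. We write $A\succeq0$ if this matrix is positive semidefinite. We have
$$A(z,\bar w)=[y(z),y(w)],$$
where $[\ ,\ ]$ is a nondegenerate Hermitian form on $\CC^K$ and the components of $y:\CC^{n+1}\to\CC^K$ are linearly independent forms of degree $d-1$. Let $W$ be the span of these components, and $U$ the span of the components of $\Phi$. For a subspace $\Pi\subset\CC^{n+1}$ put
$$Z(\Pi)=\Span\{y(z)\otimes z:\ z\in\Pi\},\qquad Z=Z(\CC^{n+1}).$$
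Give $\CC^K\otimes\CC^{n+1}$ the product Hermitian form. By (\ref{A}), the vectors $y(z)\otimes z$ have the same inner products as the vectors $\Phi(z)$. Hence
\begin{equation}\label{neg}
Z\ \text{contains no negative definite subspace of dimension }2.
\end{equation}

Let $Y\subset\PP^{K-1}$ be the closure of the image of $y$, and put $\kappa=\dim Y\le K-1$. For generic $z$, the space
$$E_z=\{a\in\CC^{n+1}:\ \partial_ay(z)\in\CC\,y(z)\}$$
has dimension $n+1-\kappa$.

For $j\ge2$, the map $F$ is called $j$-linear if each point of $\BB^n$ lies on a $j$-dimensional affine subspace on which $F$ is linear fractional. We use Huang's semi-rigidity theorem.

\begin{theorem}[{[Hu03]}]\label{huang}
Let $F\in Rat(\BB^n,\BB^N)$. If $1\le k\le n-1$ and $N-n<k(2n-k-1)/2$, then $F$ is $(n-k+1)$-linear. If $F$ has geometric rank $\kappa_0\le n-2$, then $F$ is $(n-\kappa_0)$-linear.
\end{theorem}

\begin{lemma}\label{leaf}
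If $F$ is $j$-linear, then $\kappa\le n-j$.
\end{lemma}

\begin{proof}
A point $z$ over the ball lies in a subspace $E$ of dimension $j+1$ on which $\Phi=\phi\Lambda$, with $\Lambda$ linear and $\phi$ a scalar form of degree $d-1$. For generic $w$, the form $\langle\cdot,w\rangle|_E$ does not divide $\phi$. So (\ref{A}) gives $A(\cdot,\bar w)|_E\in\CC\phi$. Thus $W|_E=\CC\phi$ and $E\subset E_z$.
\end{proof}

\begin{lemma}\label{kj}
Let $k_j=\dim W|_\Pi$ for a generic subspace $\Pi$ of dimension $j$. Then $k_j\ge\min(j,K)$, and $k_j=K$ for $j>\kappa$. Moreover $\dim Z(\Pi)\ge k_1+\dots+k_j$.
\end{lemma}

\begin{proof}
The values of $y$ at $j$ generic points span a space of dimension $\min(j,K)$. If $j>\kappa$, then $\Pi+E_z=\CC^{n+1}$ at a generic $z\in\Pi$, so $\Pi$ dominates $Y$. This proves the first two claims.

The number $\dim Z(\Pi)$ is the dimension of the span of the products of $W|_\Pi$ with linear forms. Restrict this span to a generic hyperplane $\{\ell=0\}$ of $\Pi$. The kernel contains $\ell\,W|_\Pi$, so the last claim follows by induction on $j$.
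\end{proof}

Part (a) of the next lemma is a form of the estimate of Grundmeier--Halfpap [GH15]. Part (b) uses the orthogonality argument of [GN24], which also appears in [WYZ26].

\begin{lemma}\label{lower}
{\rm(a)} If $A\succeq0$, then $N\ge\sum_{j=1}^n\min(j,K)$.

{\rm(b)} If $2\kappa\le n+1$, then $N+1\ge\kappa(\kappa+1)+(n+1-2\kappa)K$.
\end{lemma}

\begin{proof}
(a) Take a generic positive definite hyperplane $\Pi$. Then $Z(\Pi)$ is positive definite, so $\dim Z(\Pi)\le N$. Now apply Lemma \ref{kj}.

(b) Let $\Pi$ be generic, of dimension at most $n+1-\kappa$, with basis $\{e_i\}$. We claim that $\dim\Span\Phi(\Pi)\ge\dim Z(\Pi)$. Suppose $\sum c_\nu\Phi(z_\nu)=0$ with $z_\nu\in\Pi$, and write $\sum c_\nu\, y(z_\nu)\otimes z_\nu=\sum\eta_i\otimes e_i$. By (\ref{A}),
$$\sum_i[y(w),\eta_i]\,\langle w,e_i\rangle=0\quad\text{for all }w.$$
Differentiating along $a\in E_w$ gives $\sum_i[y(w),\eta_i]\langle a,e_i\rangle=0$. Since $\dim E_w^\perp=\kappa$, we have $\Pi\cap E_w^\perp=0$ for $w$ in an open set. There $[y(w),\eta_i]=0$, so every $\eta_i$ is zero. This proves the claim.

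Choose $\Pi$ of dimension $n+1-\kappa$ with both $\Pi$ and $\Pi^\perp$ generic. The spans of $\Phi(\Pi)$ and $\Phi(\Pi^\perp)$ are orthogonal, so their dimensions add up to at most $N+1$. By the claim and Lemma \ref{kj}, these dimensions are at least $\kappa(\kappa+1)/2+(n+1-2\kappa)K$ and $\kappa(\kappa+1)/2$.
\end{proof}

\begin{lemma}\label{line}
We have $k_2=d$.
\end{lemma}

\begin{proof}
Clearly $k_2\le d$. Take a $2$-dimensional subspace $L$ which meets the ball and on which $\Phi$ vanishes only at $0$. Write $A|_{L\times L}=[y_0,y_0]$ as above, with rank $K_0\ge1$. Let $W_0\subset W|_L$ be the span of the components of $y_0$. The product form on $\CC^{K_0}\otimes L$ has signature $(K_0,K_0)$. As in (\ref{neg}), the span of the vectors $y_0(z)\otimes z$ therefore has dimension at most $K_0+1$. In coordinates $u,v$ on $L$ this reads
$$\dim(uW_0+vW_0)\le K_0+1 .$$

It follows that $W_0$ consists of all multiples of one form $\phi$ by forms of degree $K_0-1$. Indeed, if $K_0>1$, put $W_1=\{f:uf,vf\in W_0\}$. Then $uvW_1=uW_0\cap vW_0$ has dimension at least $K_0-1$. Also $uW_1+vW_1\subset W_0$ has dimension greater than $\dim W_1$. So $\dim W_1=K_0-1$ and $uW_1+vW_1=W_0$, and induction applies.

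If $\phi(z)=0$, then $\Phi(z)$ is orthogonal to the nondegenerate space $\Span\Phi(L)$, so $\Phi(z)=0$ and $z=0$. Hence $\phi$ is constant and $K_0=d$.
\end{proof}

\section{Linear syzygies and the positivity of $A$}

Let $\Sigma$ be the space of bilinear forms $\sigma$ on $\CC^K\times\CC^{n+1}$ with $\sigma(y(z),z)\equiv0$. These are the linear syzygies of $y$, and $\Sigma$ is the annihilator of $Z$. For $\eta\in\CC^K$, let $\rho(\eta)$ be the rank of the pairing
$$\Sigma\times\CC^{n+1}\to\CC,\qquad(\sigma,a)\mapsto\sigma(\eta,a).$$
The function $\rho$ is subadditive and takes its maximum at a generic $\eta$.

When $\langle\ ,\ \rangle$ is replaced by a definite form, it is known that a negative square in $A$ produces at least $n$ linear syzygies. In [GH15] and [WYZ26] this is combined with Macaulay's bound on their number, which gives $n\le K(K-1)/2$. We estimate the rank $\rho$ instead.

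\begin{lemma}\label{syz}
If $A\not\succeq0$, then $\rho(\eta)\ge n$ for some $\eta$.
\end{lemma}

\begin{proof}
Let $o=(1,0,\dots,0)$. Since $[y(o),y(o)]>0$, there is $\eta$ with $[\eta,y(o)]=0$ and $[\eta,\eta]<0$. The kernel of the pairing in $\CC^{n+1}$ is $\{a:\eta\otimes a\in Z\}$. If it contained a positive vector $a$, then $\eta\otimes a$ and $y(o)\otimes o$ would be orthogonal negative vectors of $Z$, contrary to (\ref{neg}). A subspace of $\CC^{n+1}$ without positive vectors has dimension at most one.
\end{proof}

\begin{lemma}\label{rank}
For every $\eta$ we have $\rho(\eta)\le K^2/4$ and $\rho(\eta)\le5K^{3/2}$.
\end{lemma}

\begin{proof}
Differentiating $\sigma(y(z),z)\equiv0$ once and twice gives
\begin{gather}
\sigma(y(z),a)=-\sigma(\partial_ay(z),z),\label{d1}\\
\sigma(\partial_vy(z),a)+\sigma(\partial_ay(z),v)+\sigma(\partial_a\partial_vy(z),z)=0.\label{d2}
\end{gather}
By (\ref{d1}), $E_z$ lies in the kernel of the pairing for $\eta=y(z)$. So $\rho(y(z))\le\kappa$. The variety $Y$ is irreducible and spans $\PP^{K-1}$, so its secant varieties grow strictly until they fill $\PP^{K-1}$. Hence a generic $\eta$ is a combination of $K-\kappa$ values of $y$, and $\rho(\eta)\le\kappa(K-\kappa)\le K^2/4$.

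For the second bound put $s=\lfloor\sqrt K\rfloor$. For a subspace $X\subset\CC^{n+1}$, write $D_z(X)=\{\partial_ay(z):a\in X\}$, and put $D_z=D_z(\CC^{n+1})$. Add the spaces $D_z(X)$ at generic points, one after another. The increments in dimension are nonincreasing and their sum is at most $K$. So the increment at step $s+1$ is at most $K/(s+1)<s+1$. We use this observation twice.

First choose generic points $z_1,\dots,z_s$, and then vectors $v_1,\dots,v_s$, so that
\begin{equation}\label{span}
D_z\subset D_{z_1}+\dots+D_{z_s}+\Span\{\partial_{v_i}y(z)\}\quad\text{for generic }z.
\end{equation}
Let $X=\{a:\partial_ay(z_j)=0,\ 1\le j\le s\}$. It has codimension at most $sK$. Next choose generic points $z'_1,\dots,z'_s$ and put $D'=\sum_lD_{z'_l}(X)$. For generic $z$, the image of $D_z(X)$ in $\CC^K/D'$ has dimension at most $s$. Finally, let $\Sigma'$ consist of those $\sigma\in\Sigma$ for which $\sigma(\cdot,x)=0$ whenever $x$ is one of the $z_j$, $z'_l$, $v_i$. It has codimension at most $3sK$.

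Let $\sigma\in\Sigma'$ and $a\in X$. At $z=z_j$, (\ref{d2}) gives $\sigma(D_{z_j},a)=0$. At $z=z'_l$ with $v=v_i$, it gives $\sigma(\partial_{v_i}y(z'_l),a)=0$. By (\ref{span}), $\sigma(D_{z'_l},a)=0$. Applying (\ref{d2}) at $z'_l$ again, now with arbitrary $v$, we get $\sigma(\partial_ay(z'_l),v)=0$. Thus $\sigma(D',\cdot)=0$ for all $\sigma\in\Sigma'$.

By (\ref{d1}), the pairing for $\eta=y(z)$, with $z$ generic, now has rank at most $s$ on $\Sigma'\times X$. Every $\eta$ is a combination of $K$ such values. Its pairing therefore has rank at most $sK$ on $\Sigma'\times X$, and $\rho(\eta)\le sK+sK+3sK\le5K^{3/2}$.
\end{proof}

\begin{theorem}\label{pos}
Under the hypotheses on $k$ and $N$ in Theorem \ref{main}, we have $A\succeq0$ and $K\le k$.
\end{theorem}

\begin{proof}
The hypotheses imply $k\le n-1$ and $2(k-1)\le n+1$, and they say that
\begin{equation}\label{hyp}
N+1\le(k+1)n-k(k+1)/2 .
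\end{equation}
By Theorem \ref{huang} and Lemma \ref{leaf}, $\kappa\le k-1$. Suppose $A\not\succeq0$. Then $K\ge2$, so $\kappa\ge1$ and $k\ge2$. Lemmas \ref{syz} and \ref{rank} give $K^2\ge4n$ and $5K^{3/2}\ge n$.

{\it Case 1: $k(k+1)/2<n$.} Then $K^2\ge2k^2+2k+4$. So $K\ge4$ if $k=2$, and $K\ge k+3$ if $k\ge3$. The bound in Lemma \ref{lower}(b) decreases with $\kappa$ for $\kappa<K$. Hence
$$N+1\ge k(k-1)+(n+3-2k)K .$$
For $k=2$ this gives $N+1\ge4n-2$, contrary to (\ref{hyp}). For $k\ge3$ it gives $N+1\ge(k+3)n-k^2-4k+9$. With (\ref{hyp}) we obtain $2n\le(k^2+7k)/2-9<k(k+1)$, a contradiction.

{\it Case 2: $n\le k(k+1)/2$ and $64k^3\le n^2$.} Since $n\le k^2$, we have $k\ge64$ and $n\ge8k^{3/2}\ge64k$. Also $K\ge(8/5)^{2/3}k>4k/3$. Lemma \ref{lower}(b) gives
$$N+1\ge(n-2k)K>\tfrac{31}{24}\,kn>(k+1)n,$$
again contrary to (\ref{hyp}).

Thus $A\succeq0$. If $K\ge k+1$, Lemma \ref{lower}(a) gives $N\ge(k+1)n-k(k+1)/2$, which is excluded.
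\end{proof}

\section{Proofs of Theorems \ref{main} and \ref{sharp}}

In this section $z\in\CC^n$ is the affine coordinate, except in Remark \ref{k2}, and $(\ |\ )$ is the Euclidean inner product.

\begin{proof}[Proof of Theorem \ref{main}]
Let $\|T\|\le1$, and write $g=g_T$ and $h=(1,g)$. The linear map $C(z):x\mapsto T(z\otimes(0,x))$ has norm at most $\|z\|$. So $g=(I-C(z))^{-1}T(z\otimes(1,0))$ is holomorphic in $\BB^n$. By Cramer's rule $F_T$ is rational of degree at most $k$. From $\|F_T\|^2=\|z\otimes h\|^2-\|g\|^2$ we get
\begin{equation}\label{def}
1-\|F_T(z)\|^2=(1-\|z\|^2)\,\|h(z)\|^2 .
\end{equation}
So $F_T$ is proper once $g$ is known to be bounded. We prove this by induction on $k$, the case $k=1$ being trivial. It is clear if $I-C(\zeta)$ is invertible for all $\|\zeta\|=1$. Otherwise $T(\zeta\otimes(0,x))=x$ for some unit vectors $\zeta$ and $x$. Since $T$ is a contraction, $T^*x=\zeta\otimes(0,x)$. Therefore $(g(z)|x)=(z|\zeta)(g(z)|x)$, and $g$ takes its values in $x^\perp$. Then $g$ solves the equation of the same type for a compression of $T$, with $k-1$ in place of $k$. This proves the first assertion.

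Now let $F$ be as in the second assertion, normalized by $F(0)=0$. By Theorem \ref{pos}, dividing (\ref{A}) by $\Phi_0(z)\overline{\Phi_0(w)}$ gives
$$1-(F(z)|F(w))=(1-(z|w))\,(h(z)|h(w))$$
for a holomorphic map $h:\BB^n\to\CC^k$. Setting $w=0$ gives $(h(z)|h(0))\equiv1$. After a unitary change we may thus write $h=(1,g)$, and then
$$(z\otimes h(z)\,|\,w\otimes h(w))=(F(z)|F(w))+(g(z)|g(w)).$$
We now use the isometry argument of [BTV01]. The assignment $z\otimes h(z)\mapsto(F(z),g(z))$ extends to an isometry on the span of the vectors $z\otimes h(z)$. Let $T$ be its second component, extended by zero on the orthogonal complement. Then $\|T\|\le1$, $g=g_T$, and $(F(z)|F(w))=(F_T(z)|F_T(w))$. Hence $F$ and $F_T$ differ by a unitary map.
\end{proof}

\begin{remark}\label{k2}
Let $k=2$. If $K=1$, Lemma \ref{line} gives $d=1$. If $K=2$, it gives $d=2$, so $A=|f_1|^2+|f_2|^2$ with linear forms $f_1,f_2$. Their common zeros are zeros of $\Phi$ and so miss the closed ball. After a substitution from $U(n,1)$ and a scaling, $A=|z_0|^2+c|z_n|^2$ with $c>0$. Since (\ref{A}) has only one negative square, $c\le1$. This is the polynomial of $F_\theta$ with $\sin^2\theta=c$, so we recover the theorem of [HJX06].
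\end{remark}

\begin{proof}[Proof of Theorem \ref{sharp}]
The quadrics below were suggested by McCullough's ideals of large projective dimension [Mc11]. Let $t=\lceil n^{1/3}\rceil$, so that $2\le t\le n/2$, and let $J=\lceil n/t\rceil-2$. Call the first $2t$ coordinates $x_1,\dots,x_t,u_1,\dots,u_t$. Arrange the others in a $J\times t$ matrix $(a_{ji})$, putting zeros in any unused places of the last row. Let $G$ be the list of the $t^2-1+J$ quadrics
$$x_iu_l\ \ (i\ne l),\qquad x_iu_i-x_1u_1\ \ (i\ge2),\qquad \sum_ia_{ji}x_i\ \ (1\le j\le J).$$
The quadric $f=x_1u_1$ is not in their span. Modulo the ideal they generate, for $l\ne i$,
$$x_if\equiv x_l(x_iu_l)\equiv0,\qquad u_if\equiv u_l(x_lu_i)\equiv0,\qquad a_{jl}f\equiv u_l\sum_{m}a_{jm}x_m\equiv0 .$$
So each component of $zf$ is a linear combination of the components of $z\otimes G$. Put $A_2=\|G\|^2-\varepsilon|f|^2$. For small $\varepsilon>0$, the polynomial $\|z\|^2A_2$ is a sum of at most $n(t^2-1+J)$ squared moduli of cubic forms.

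Put $A=1+\|x\|^2+\varepsilon'A_2$. Then
$$1-(1-\|z\|^2)A=\big(\|z\|^2-\|x\|^2\big)+\big(\|z\|^2\|x\|^2-\varepsilon'A_2\big)+\varepsilon'\|z\|^2A_2 .$$
The quadrics in $G$ and $f$ lie in the span of the components of $z\otimes x$. So for small $\varepsilon'>0$ the middle term is a sum of at most $nt$ squared moduli. The right side is therefore $\|F\|^2$ for a cubic polynomial map $F$ with
$$N\le n(t^2+t+J)=(2+o(1))\,n^{5/3}$$
components. This map is proper, and its polynomial $A$ has a negative square. By (\ref{def}), every map equivalent to an $F_T$ has $A\succeq0$.
\end{proof}

\section{Degree estimates}

We return to the notation of \S2. We write $(\alpha^e)$ for the ideal generated by $\alpha^e$.

\begin{lemma}\label{hyper}
Let $H\subset\CC^{n+1}$ be a generic hyperplane and put $P=U|_H$. Then $\dim P\le N$. There is an integer $\delta\le d$ such that, for a generic linear form $\alpha$ on $H$, the space $P\cap(\alpha)$ contains a $\delta$-dimensional subspace $V_\alpha$ with the following properties:

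{\rm(i)} $V_\alpha$ restricts injectively to a generic $2$-dimensional subspace of $H$;

{\rm(ii)} $d\le\sum_{e\ge1}\dim\big(V_\alpha\cap(\alpha^e)\big)$.

\noindent If $\kappa\le n-1$ or $A\succeq0$, then $\delta=d$.
\end{lemma}

\begin{proof}
Consider flags $\CC p\subset L=\Span\{p,v\}$. Put $\beta=\langle\cdot,p\rangle$, $\alpha=\langle\cdot,v\rangle$ and $H=p^\perp$. Let
$$W_L=\Span\{A(\cdot,\bar w):\ w\in L\}.$$
By Lemma \ref{line}, $\dim W_L=\dim\Span y(L)=d$ for generic $L$. The nonzero element $\beta A(\cdot,\bar p)$ of $U$ vanishes on $H$, so $\dim P\le N$. Put $V_\alpha=\alpha\,W_L|_H$, and let $\delta$ be its dimension for a generic flag. By (\ref{A}),
$$V_\alpha=\{\langle\Phi(\cdot),\xi\rangle|_H:\ \xi\in\Span\Phi(L)\}\subset P .$$
For fixed generic $p$, the form $\alpha|_H$ is generic when $L$ is.

(i) The flags with $\langle p,p\rangle=0$ and $L\subset H$ form a nonempty set invariant under $SU(n,1)$. This set is Zariski dense, because $SU(n,1)$ is Zariski dense in $SL_{n+1}(\CC)$. Choose such a flag with $\dim V_\alpha=\delta$ and $\dim W_L=d$. The vector $\Phi(p)$ is nonzero, null, and orthogonal to $\Phi(H)$.

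Suppose that $\xi\in\Span\Phi(L)$ and that $\langle\Phi(\cdot),\xi\rangle$ vanishes on $L$. Then $\xi$ is null and orthogonal to $\Phi(p)$. So $\xi\in\CC\Phi(p)$, and the function vanishes on $H$. Thus $\dim W_L|_{L}=\delta$.

The triples $(\CC p,L,L')$, with $L'\subset p^\perp$ of dimension $2$, form an irreducible variety when the flag is given the conjugate complex structure. The condition $\dim W_L|_{L'}\ge\delta$ is Zariski open on it, and we have just seen that it holds at one point. This proves (i).

If $A\succeq0$, then $\dim W_L|_L=\dim W_L$, so $\delta=d$. If $\kappa\le n-1$, then $W$ restricts injectively to a generic $H$ by Lemma \ref{kj}, and again $\delta=d$.

(ii) We use a standard device for generic hyperplane sections (compare [HSY26]). For a generic flag, the dimension of $W_L\cap((\beta+\tau\alpha)^e)$ is constant for small $\tau$. So any $\beta^e\phi\in W_L$ extends to a holomorphic family $(\beta+\tau\alpha)^e\phi_\tau\in W_L$. Differentiating $e$ times at $\tau=0$ and restricting to $H$ gives $\alpha^e\phi|_H\in W_L|_H$. Hence $\beta^e\phi\mapsto\alpha^{e+1}\phi|_H$ embeds
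$$\big(W_L\cap(\beta^e)\big)\big/\big(W_L\cap(\beta^{e+1})\big)$$
into $V_\alpha\cap(\alpha^{e+1})$. Summing over $e\ge0$ gives (ii).
\end{proof}

Take generic coordinates $x_1,\dots,x_n$ on $H$. Let $M$ be the set of leading monomials of $P$ in the reverse lexicographic order. By Galligo's theorem [Ei95, \S15.9], $M$ is strongly stable: replacing a factor $x_j$ of a member by $x_i$, with $i<j$, gives another member.

Let $P_b$ be the restriction of $P$ to $\{x_{b+1}=\dots=x_n=0\}$. Its leading monomials are the members of $M$ in $x_1,\dots,x_b$. Let $M_{b,e}$ be the set of monomials $\nu$ in $x_1,\dots,x_b$ with $\nu x_b^e\in M$. It is strongly stable, and $x_iM_{b,e+1}\subset M_{b,e}$ for $i\le b$. The monomials divisible by $x_b^e$ come last in the order, so
$$c_{b,e}:=|M_{b,e}|=\dim\big(P_b\cap(x_b^e)\big).$$

For $b\ge2$, Lemma \ref{hyper}(i) shows that $V_{x_b}$ restricts injectively to the coordinate plane of $x_1$ and $x_b$. Hence $\epsilon_b:=c_{b,1}-\delta\ge0$, and by (ii),
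\begin{equation}\label{dd}
d\le\delta+\sum_{e\ge2}c_{b,e}\qquad(2\le b\le n).
\end{equation}
Counting the members of $M$ by their last variable gives
\begin{equation}\label{NN}
N\ge|M|=1+(n-1)\delta+\sum_{b=2}^n\epsilon_b .
\end{equation}

\begin{lemma}\label{stable}
If $S$ is a strongly stable set of monomials with $|S|<2^s$, then at most $(s/i)|S|$ of its members are divisible by $x_i$.
\end{lemma}

\begin{proof}
Suppose a member involves $r$ distinct variables. Replacing one factor of each variable in a subset of the last $r-1$ by the first variable gives $2^{r-1}$ members. So $r\le s$.

For $j<i$, interchanging $x_i$ and $x_j$ embeds the members divisible by $x_i$ but not $x_j$ into those divisible by $x_j$ but not $x_i$. So each of $x_1,\dots,x_i$ divides at least as many members as $x_i$ does. Now count the pairs consisting of a member and a variable dividing it.
\end{proof}

\begin{proof}[Proof of Theorem \ref{degree}]
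If $\delta=d$, the assertion follows from (\ref{NN}). In case (a), $F$ is $2$-linear by Theorem \ref{huang}, so $\kappa\le n-2$ by Lemma \ref{leaf}. In case (b), $A\succeq0$ by (\ref{def}). In both cases $\delta=d$ by Lemma \ref{hyper}.

In case (c) we may assume $d>\delta$. Put $s=\lfloor n/24\rfloor$ and $\mu_b=c_{b,2}$. For $b\ge8s$, Lemma \ref{stable} gives $c_{b,e+1}\le c_{b,e}/8$. So (\ref{dd}) yields
\begin{equation}\label{mu}
\mu_b\ge\tfrac78(d-\delta)>0\qquad(8s\le b\le n).
\end{equation}
We claim that
\begin{equation}\label{rec}
\epsilon_b\ge4.8\,\mu_b-\mu_{b-6}\qquad(8s+6\le b\le n).
\end{equation}

Let $I$ be the ideal $x_b\cdot(x_{b-6},\dots,x_b)$. Among the monomials of degree $d$ in $x_1,\dots,x_b$, those in $I$ come last in the order. So $\dim(P_b\cap I)$ is the number of members of $M_{b,1}$ divisible by one of $x_{b-6},\dots,x_b$. For $0\le i\le6$, repeated use of Lemma \ref{stable} shows that at least $(7/8)^i\mu_b$ members of $M_{b,2}$ involve only $x_1,\dots,x_{b-i}$. Multiplying them by $x_{b-i}$ gives members of $M_{b,1}$ whose last variable is $x_{b-i}$. Therefore
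$$\dim(P_b\cap I)\ge\sum_{i=0}^6(7/8)^i\mu_b\ge4.8\,\mu_b .$$

Now restrict $P_b\cap(x_b)$ to the subspace $\Pi$ defined by the further equations $x_{b-6}=\dots=x_{b-1}=0$. This restriction is injective on the image of $V_{x_b}$, so its kernel has dimension at most $\epsilon_b$. It maps $P_b\cap I$ into $P|_\Pi\cap(x_b^2)$. The last space has dimension $\mu_{b-6}$, because $\Pi$ is a generic subspace of dimension $b-6$ and $x_b$ is a generic linear form on it. This proves (\ref{rec}).

Put $m(t)=\sum_{b=t}^n\mu_b$. Then $1\le m(14s)\le m(8s)\le N<2^s$. So one of the $s$ numbers $t=8s+6,\,8s+12,\dots,14s$ satisfies $m(t-6)\le2m(t)$. For this $t$, (\ref{rec}) and (\ref{mu}) give
$$\sum_{b=t}^n\epsilon_b\ge4.8\,m(t)-m(t-6)\ge2.8\cdot\tfrac78\,(n-14s)(d-\delta)\ge n(d-\delta),$$
where we used $n-14s\ge10n/24$. By (\ref{NN}), $N\ge1+(n-1)d$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{general}]
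Let $S$ be a strongly stable set of monomials of degree $D$ in $x_1,\dots,x_n$, with $|S|\le\binom{n+r-1}{r}$. Put $S'=\{\nu:\nu x_n\in S\}$. If $r=0$, then $S'$ is empty. We claim that $|S'|\le\binom{n+r-2}{r-1}$ if $r\ge1$.

Otherwise $D>r$, and the lexicographic initial segment of degree $D-1$ and size $|S'|$ contains all multiples of $x_1^{D-r}$ together with $x_1^{D-r-1}x_2^r$. Its products with the variables then number more than $\binom{n+r-1}{r}$. By Macaulay's theorem [Ma27], lexicographic initial segments minimize the number of such products, so the same holds for $S'$. But the products of $S'$ with the variables lie in $S$, a contradiction.

Applying the claim repeatedly, starting from $M$, gives $c_{n,e}\le\binom{n+t-e-1}{t-e}$ for $e\le t$, and $c_{n,e}=0$ for $e>t$. By (\ref{dd}),
$$d\le\sum_{e=1}^t\binom{n+t-e-1}{t-e}=\binom{n+t-1}{t-1}.\qedhere$$
\end{proof}

\bigskip
\centerline{\bf References}
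\medskip
\parindent=0pt
\parskip=3pt

[AHJY16] J. Andrews, X. Huang, S. Ji and W. Yin, Mapping $\BB^n$ into $\BB^{3n-3}$, Comm. Anal. Geom. 24 (2016).

[BTV01] J. A. Ball, T. T. Trent and V. Vinnikov, Interpolation and commutant lifting for multipliers on reproducing kernel Hilbert spaces, Oper. Theory Adv. Appl. 122, 89--138 (2001).

[CS90] J. Cima and T. J. Suffridge, Boundary behavior of rational proper maps, Duke Math. J. 60, 135--138 (1990).

[DL09] J. P. D'Angelo and J. Lebl, On the complexity of proper holomorphic mappings between balls, Complex Var. Elliptic Equ. 54 (2009).

[Eb17] P. Ebenfelt, On the HJY gap conjecture in CR geometry vs.\ the SOS conjecture for polynomials, Contemp. Math. 681 (2017).

[Ei95] D. Eisenbud, Commutative Algebra with a View Toward Algebraic Geometry, Springer, 1995.

[Fa86] J. Faran, The linearity of proper holomorphic maps between balls in the low codimension case, J. Differential Geom. 24, 15--17 (1986).

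[GN24] Y. Gao and S.-C. Ng, A hyperplane restriction theorem for holomorphic mappings and its application for the gap conjecture, Math. Ann. (2024); arXiv:2110.07673.

[GH15] D. Grundmeier and J. Halfpap, An application of Macaulay's estimate to sums of squares problems in several complex variables, Proc. Amer. Math. Soc. 143 (2015).

[Ha05] H. Hamada, Rational proper holomorphic maps from $\BB^n$ into $\BB^{2n}$, Math. Ann. 331, 693--711 (2005).

[HSY26] T. Hu, M. Shi and P. Yuan, Sharp degree bound for rational proper maps from $\BB^2$ to $\BB^4$, arXiv:2609.15698.

[Hu99] X. Huang, On a linearity problem for proper holomorphic maps between balls in complex spaces of different dimensions, J. Differential Geom. 51, 13--33 (1999).

[Hu03] X. Huang, On a semi-rigidity property for holomorphic maps, Asian J. Math. 7, 463--492 (2003).

[HJ01] X. Huang and S. Ji, Mapping $\BB^n$ into $\BB^{2n-1}$, Invent. Math. 145, 219--250 (2001).

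[HJX05] X. Huang, S. Ji and D. Xu, Several results for holomorphic mappings from $\BB^n$ into $\BB^N$, Contemp. Math. 368, 267--293 (2005).

[HJX06] X. Huang, S. Ji and D. Xu, A new gap phenomenon for proper holomorphic mappings from $\BB^n$ into $\BB^N$, Math. Res. Lett. 13, 515--529 (2006).

[HJY14] X. Huang, S. Ji and W. Yin, On the third gap for proper holomorphic maps between balls, Math. Ann. 358 (2014); arXiv:1201.6440.

[JY20] S. Ji and W. Yin, D'Angelo conjecture in the third gap interval, Math. Z. (2020); arXiv:1904.11661.

[LP12] J. Lebl and H. Peters, Polynomials constant on a hyperplane and CR maps of spheres, Illinois J. Math. 56 (2012).

[Ma27] F. S. Macaulay, Some properties of enumeration in the theory of modular systems, Proc. London Math. Soc. 26, 531--555 (1927).

[Mc11] J. McCullough, A family of ideals with few generators in low degree and large projective dimension, Proc. Amer. Math. Soc. 139 (2011).

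[Me06] F. Meylan, Degree of a holomorphic map between unit balls from $\CC^2$ to $\CC^n$, Proc. Amer. Math. Soc. 134 (2006).

[WYZ26] Z. Wang, C. Yue and X. Zhou, A proof of Ebenfelt's weak SOS conjecture, arXiv:2609.27665.

[W79] S. Webster, On mapping an $n$-ball into an $(n+1)$-ball in complex spaces, Pacific J. Math. 81, 267--272 (1979).

\end{document}
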